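\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\W}{\mathrm{W}}
\newcommand{\Wnr}{\mathrm{W}_{\mathrm{nr}}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\HP}{\mathrm{HP}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\ph}{\operatorname{ph}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\tr}{\operatorname{tr}}
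\newcommand{\Sym}{\operatorname{Sym}}

\begin{document}

\title[The purity defect for Witt groups]{The exponent of the purity defect for Witt groups of regular schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The optimal exponent of the cokernel of $\W(X)\to\Wnr(X)$ is determined for regular schemes $X$ of any given dimension $d$ with $2$ invertible. It equals $2^{4j-\alpha(j)}$, where $j=\lfloor (d-1)/4\rfloor$ and $\alpha(j)$ is the sum of the binary digits of $j$. We also find the optimal exponent of each differential leaving $\Wnr(X)$ in the Gersten--Witt spectral sequence. The upper bounds come from the Borel classes of triple tensor products of symplectic bundles, and the lower bounds from equivariant $\K$-theory.
\end{abstract}

\maketitle

\section{Introduction}

The Witt group $\W(X)$ of a scheme classifies vector bundles with a nondegenerate symmetric form modulo the metabolic ones (see \cite{Bal05} for a survey). Throughout the paper a \emph{regular scheme} is understood to be separated and noetherian, of finite Krull dimension, with $2$ invertible. Let $X$ be an integral regular scheme with function field $K$. The generic fibre of a symmetric bundle lies in the \emph{unramified Witt group} $\Wnr(X)\subset\W(K)$, which consists of the classes coming from $\W(\mathcal O_{X,x})$ for every point $x$ of codimension one. The purity problem asks to what extent the converse holds. We call the cokernel of $\W(X)\to\Wnr(X)$ the \emph{purity defect} of $X$.

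The defect vanishes in dimension at most $2$ by Colliot-Th\'el\`ene and Sansuc \cite{CTS79}, for affine schemes of dimension $3$ by Ojanguren, Parimala, Sridharan and Suresh \cite{OPSS99}, and in dimension at most $4$ by Balmer and Walter \cite{BW02}. It also vanishes for local rings containing a field \cite{OP99}. An account of these results is given in \cite{Au11}. In higher dimensions an unramified class meets an obstruction in each of the codimensions $5,9,13,\dots$, namely a differential of the Gersten--Witt spectral sequence of \cite{BW02}. Purity in this range is the subject of \cite[Question~3.13]{AW15}, and the first obstruction is discussed in \cite{EKW21}.

We solve the quantitative problem: for each dimension we find the least integer that annihilates the defect of every regular scheme. We know of no earlier bound valid for all regular schemes of a given dimension $d\ge5$. Write $v_2$ for the $2$-adic valuation and $\alpha(j)$ for the sum of the binary digits of $j$, and put
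\[
N_j=\prod_{i=1}^{j}2^{3+v_2(i)}=2^{4j-\alpha(j)}.
\]
Thus $N_0,N_1,N_2,N_3,\dots=1,8,128,1024,\dots$. The results are as follows (see Theorems~\ref{thm:upper}, \ref{thm:lower}, \ref{thm:projective} and~\ref{thm:rings}).

\begin{theorem}\label{thm:A}
Let $d\ge1$ and $j=\lfloor (d-1)/4\rfloor$. The purity defect of every integral regular scheme of dimension $d$ is annihilated by $N_j$. There is a regular domain of dimension $d$ containing $\Q$ whose purity defect has an element of order $N_j$.
\end{theorem}

Let $\W^{(c)}(X)\subset \W(K)$ be the group of classes that extend to the complement of a closed subset of codimension at least $c$. Then $\W^{(5)}(X)=\Wnr(X)$, and $\W^{(4i+1)}(X)/\W^{(4i+5)}(X)$ is the image of the $i$-th obstruction. Stated in terms of codimension, the bound is already attained by varieties.

\begin{theorem}\label{thm:B}
For an integral regular scheme $X$ and $i\ge1$, the group $\W^{(4i+1)}(X)/\W^{(4i+5)}(X)$ is annihilated by $2^{3+v_2(i)}$. For every $j\ge1$ there is a smooth affine variety $X$ over $\Q$ such that $\Wnr(X)/\W^{(4j+5)}(X)$ has an element of order $N_j$. In particular, none of the numbers $2^{3+v_2(i)}$ can be lowered.
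\end{theorem}

The rings in Theorem~\ref{thm:A} are not finitely generated, and the varieties in Theorem~\ref{thm:B} have large dimension. We do not determine the optimal exponent for varieties of a fixed dimension, but we show that it grows exponentially, even for projective ones.

\begin{theorem}\label{thm:C}
For every $d\ge12$ there is a smooth projective variety of dimension $d$ over $\Q$ whose purity defect has an element of order at least $2^{\lfloor d/2\rfloor-\lceil\log_2d\rceil-1}$.
\end{theorem}

The upper bound is based on the method by which Ananyevskiy \cite{An17} computed the stable operations in derived Witt theory. On a suspension the Borel classes become additive. His formula for the Borel classes of a triple tensor product then shows that the Bott map acts on them by an explicit triangular matrix with diagonal entries $1,9,25,\dots$. We apply this to the punctured affine space $\A^{4i+1}-\{0\}$, which is an $i$-fold Bott suspension of $\mathbb G_m$ and carries the universal singularity of a symmetric bundle in codimension $4i+1$. The integral eigenvectors of the matrix give natural endomorphisms $\psi_k$ of $\W(X)$, for $k$ odd, with the following property (Lemmas~\ref{lm:theta} and~\ref{lm:residue}).

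\begin{lemma}
The operation $\psi_k$ is the identity on the Witt group of a field, and it multiplies residues in codimension $4i+1$ by $k^{2i}$.
\end{lemma}

\noindent So a singularity in codimension $4i+1$ can be removed at the cost of multiplying the generic class by $k^{2i}-1$. The number $N_j$ is itself visible in \cite{An17}: it is the denominator of the constant term of the polynomial $\prod_{i<j}(v-(2i+1)^2)/(4^j(2j)!)$, one of the generators of the integral cooperations found there.

The $\psi_k$ play the role of Adams operations, which were constructed for Grothendieck--Witt and Witt groups by Fasel and Haution \cite{FH20}, building on work of Zibrowius. The idea of bounding differentials by Adams operations is familiar from algebraic $\K$-theory, see \cite{Sou85,Mer10}. For the lower bound we construct a variety on which every global lift of a certain unramified class has constant Pontryagin character in the relevant range, and we test such a lift in equivariant $\K$-theory. The passage from varieties to rings of small dimension adapts a construction of Claborn and Fossum \cite{CF68}.

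Section~2 collects the facts about Witt groups that we use. In Section~3 we define the operations, and in Section~4 we compute their effect on residues and deduce the upper bounds. Section~5 contains the topological preliminaries. The varieties are constructed in Section~6 and the rings in Section~7.

\section{Recollection on Witt groups with supports}

In this section we describe how a Witt class is extended across a closed subset. We write $\W^n_Z(X)$ for the derived Witt groups of a regular scheme $X$ with supports in $Z$. They are $4$-periodic in $n$, and $\W^0(X)=\W(X)$. They satisfy localization, excision and homotopy invariance, and they commute with filtered colimits of rings \cite{Bal01,Bal05}. The boundary map of the localization sequence is denoted by $\partial$. Varieties are integral and defined over $\Q$.

\begin{theorem}[{\cite[\S6]{BW02}, \cite{BG05}}]\label{thm:devissage}
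\leavevmode
\begin{enumerate}
\item Let $(R,\mathfrak m)$ be a regular local ring of dimension $c$. Then $\W^n_{\mathfrak m}(R)=0$ for $n\not\equiv c\bmod 4$. The group $\W^c_{\mathfrak m}(R)\cong\W(R/\mathfrak m)$ is generated by the products of the forms $\langle a\rangle$, $a\in R^\times$, with the Koszul complex of a fixed regular system of parameters.
\item For a regular scheme $S$, the $\W(S)$-module $\W^c_{0}(\A^c_S)$ of classes supported on the zero section is freely generated by the Koszul complex of the coordinates. This generator equals $\partial\kappa$ for some $\kappa\in\W^{c-1}(\A^c_S-\{0\})$.
\end{enumerate}
\end{theorem}

\begin{definition}
Let $X$ be an integral regular scheme with function field $K$, and let $c\ge1$. We denote by $\W^{(c)}(X)$ the union of the images of $\W(X-Z)\to\W(K)$ over all closed subsets $Z$ of codimension at least $c$. For such a $Z$, a class $w\in\W(X-Z)$ and a point $z\in Z$ of codimension $c$, the \emph{residue} $\partial_zw\in\W^1_z(\mathcal O_{X,z})$ is the boundary of the restriction of $w$ to the punctured spectrum of $\mathcal O_{X,z}$.
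\end{definition}

For $c>\dim X$ the group $\W^{(c)}(X)$ is the image of $\W(X)$.

\begin{lemma}\label{lm:extension}
In this notation, suppose that $\partial_zw=0$ for all $z\in Z$ of codimension $c$. Then $w$ extends to $X-Z'$ for some closed $Z'\subset Z$ of codimension at least $c+1$.
\end{lemma}
\begin{proof}
The points $z$ are among the finitely many generic points of $Z$. The germ of $\partial w\in\W^1_Z(X)$ at $z$ is $\partial_zw$, so $\partial w$ vanishes on an open neighbourhood $V_z$ of $z$. Shrink $V_z$ so that it meets no other irreducible component of $Z$, and put $Z'=Z-\bigcup V_z$. Then $Z-Z'$ is the disjoint union of the sets $Z\cap V_z$. By excision $\partial w$ restricts to zero in $\W^1_{Z-Z'}(X-Z')$, and the localization sequence gives the extension.
\end{proof}

Together with Theorem~\ref{thm:devissage}(1) this has the following consequence.

\begin{corollary}\label{cor:gaps}
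One has $\Wnr(X)=\W^{(2)}(X)$, and $\W^{(4j+2)}(X)=\W^{(4j+5)}(X)$ for all $j\ge0$.
\end{corollary}

\begin{lemma}\label{lm:homotopy}
Let $X'\to X$ be a torsor under a vector bundle over a smooth variety. Then $\W^{(c)}(X)\to\W^{(c)}(X')$ is bijective for every $c\ge2$.
\end{lemma}
\begin{proof}
The Gersten--Witt spectral sequence \cite{BW02} arises from the filtration by codimension of support, so it is functorial for flat morphisms. Its term $E_c^{0,0}$ consists of the classes in $\W(K)$ whose boundary comes from supports of codimension at least $c$. By localization this is $\W^{(c)}(X)$. The second page consists of the cohomology groups of the Gersten--Witt complex. These are homotopy invariant \cite[Chapitre~11]{Fas08}, and by Mayer--Vietoris they are invariant under torsors of the above kind. Hence the map of spectral sequences is an isomorphism from the second page on.
\end{proof}

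\section{Additive operations arising from Borel classes}

In this section we define operations on $\W(X)$ for every regular scheme $X$ and compute their behaviour under the Bott map. Write $\W^{\pm}(X)=\W^0(X)\oplus\W^2(X)$ for the commutative Witt ring of symmetric and symplectic bundles.

\begin{definition}
For a symplectic bundle $E$ of rank $2r$ over $X$, the \emph{total Borel class} $b_z(E)=\sum b_n(E)z^n\in\W^{\pm}(X)[[z]]$ is defined by
\[
b_{t/(1+t^2)}(E)=(1+t^2)^{-r}\sum_n[\Lambda^nE]\,t^n.
\]
It takes orthogonal sums to products, so it extends to formal differences of symplectic bundles. The classes $s_n$ are defined by $\sum s_nz^n=-z\frac{d}{dz}\ln b_{-z}$.
\end{definition}

\begin{remark}\label{rem:borel}
In rank $2$ one gets $b_z(E)=1+[E]z$. By the splitting principle \cite[Theorem~10.2]{PW10a}, on smooth varieties these are the Borel classes of Panin and Walter, with the Bott element set to $1$ (cf.\ \cite[Lemma~8.1]{An17}). Two more properties can be read off from the definition. For a unit $a$ we have $b_n(\langle a\rangle E)=\langle a\rangle^nb_n(E)$. For hyperbolic $E$ the series $b_z(E)$ is even, because the odd exterior powers of $E$ are hyperbolic.
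\end{remark}

Let $\HP^1=\mathrm{Sp}_4/(\mathrm{Sp}_2\times\mathrm{Sp}_2)$ be the quaternionic projective line, an affine scheme with a base point. Let $\Hs$ be its tautological symplectic bundle of rank $2$, and let $\mathrm H_-$ be the trivial symplectic plane. Put $u=\Hs-\mathrm H_-$ and $e=[\Hs]\in\W^2(\HP^1)$. We use two results of \cite{PW10c}, where the base is an arbitrary regular scheme.
\begin{itemize}
\item The $\W^*(X)$-module $\W^*(\HP^1\times X)$ is free on $1$ and $e$, and $e^2=0$.
\item In the pointed motivic homotopy category $\HP^1\cong\mathrm S^{4,2}$.
\end{itemize}
On a product of several copies of $\HP^1$ we write $e_1,e_2,\dots$ for the pullbacks of $e$.

\begin{definition}
Let $y$ be a symmetric bundle over $X$. The series $b_z(u\boxtimes y)$ restricts to $1$ over the base point of $\HP^1$, so its coefficients of positive degree are multiples of $e$. Define $\theta_l(y)\in\W(X)$ by
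\[
b_{2l+1}(u\boxtimes y)=e\cdot\theta_l(y),\qquad l\ge0.
\]
For an odd number $k=2m+1\ge1$ put
\[
\psi_k=\sum_{l=0}^m(-1)^l\binom{m+l}{2l}\theta_l.
\]
\end{definition}

\begin{lemma}\label{lm:theta}
The maps $\theta_l$ and $\psi_k$ induce endomorphisms of the group $\W(X)$, natural in $X$, which commute with multiplication by $\langle a\rangle$ for every unit $a$. The operation $\psi_k$ fixes all diagonal forms.
\end{lemma}
\begin{proof}
Additivity in $y$ follows from the multiplicativity of $b_z$ and $e^2=0$. By Remark~\ref{rem:borel}, $\theta_l$ commutes with $\langle a\rangle$ and vanishes on hyperbolic bundles. A metabolic bundle becomes hyperbolic on a Jouanolou--Thomason device of $X$, which is an affine scheme with the same Witt group. Hence $\theta_l$ vanishes on metabolic bundles too. Finally, $b_z(u\boxtimes\langle1\rangle)=1+ez$, so $\psi_k\langle1\rangle=\langle1\rangle$.
\end{proof}

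The next result is the main input from \cite{An17}. It is derived there from the triple tensor product formula \cite[Lemma~8.2]{An17}, which for a symplectic bundle $E$ of rank $2$ and class $\xi$ specializes to
\[
b_z(\Hs\boxtimes\Hs\boxtimes E)=(1-\xi^2z^2)^2+e_1e_2\,\xi\,\bigl(z+(\xi^2-8)z^3\bigr).
\]

\begin{theorem}[{\cite[Lemma~9.1]{An17}}]\label{thm:ternary}
Let $x$ be a virtual symplectic bundle of rank zero over a smooth variety $Y$. Then for all $l\ge0$ one has, on $\HP^1\times\HP^1\times Y$,
\[
s_{2l+1}(u\boxtimes u\boxtimes x)=e_1e_2\bigl((2l+1)^2s_{2l+1}(x)-8l(2l+1)s_{2l-1}(x)\bigr).
\]
\end{theorem}

\begin{lemma}\label{lm:eigen}
Let $Y$ be a smooth variety such that $\W^*(Y)$ has no odd torsion. Then $\psi_k(e_1e_2y)=k^2e_1e_2\psi_k(y)$ for all $y\in\W(Y)$.
\end{lemma}
\begin{proof}
Since $e^2=0$, the definition of $s_n$ gives $s_{2l+1}(u\boxtimes y)=(2l+1)e\,\theta_l(y)$. The same formula applies to the virtual symmetric bundle $u\boxtimes u\boxtimes y$, whose Witt class is $e_1e_2y$. Apply Theorem~\ref{thm:ternary} to $x=u\boxtimes y$ and cancel $(2l+1)e$. This gives
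\[
\theta_l(e_1e_2y)=e_1e_2\bigl((2l+1)^2\theta_l(y)-8l(2l-1)\theta_{l-1}(y)\bigr).
\]
The coefficients $a_l=(-1)^l\binom{m+l}{2l}$ vanish for $l>m$ and satisfy
\[
8(l+1)(2l+1)a_{l+1}=-4(m-l)(m+l+1)a_l=\bigl((2l+1)^2-k^2\bigr)a_l.
\]
Hence the coefficient of $e_1e_2\theta_l(y)$ in $\psi_k(e_1e_2y)$ is
\[
(2l+1)^2a_l-8(l+1)(2l+1)a_{l+1}=k^2a_l.\qedhere
\]
\end{proof}

\section{Operations and residues}

In this section we prove the upper bounds in Theorems~\ref{thm:A} and~\ref{thm:B}.

\begin{lemma}\label{lm:residue}
Let $(R,\mathfrak m)$ be a regular local ring of dimension $c=4i+1\ge5$ with punctured spectrum $U$. Then
\[
\partial\psi_k(y)=k^{2i}\partial y\in\W^1_{\mathfrak m}(R)
\]
for every $y\in\W(U)$ and every odd $k\ge1$.
\end{lemma}
\begin{proof}
We first prove the same formula for the class $\kappa\in\W(\A^c_S-\{0\})$ of Theorem~\ref{thm:devissage}(2), with $S=\Spec\Z[\frac12]$. Since $\W(\Z[\frac12])\to\W(\Q)$ is injective, it suffices to do this over $\Q$.

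Put $T=(\HP^1)^{2i}\times\mathbb G_m$, and consider the composition
\[
T\to(\HP^1)^{\wedge2i}\wedge\mathbb G_m\cong\mathrm S^{8i+1,4i+1}\cong\A^c-\{0\}
\]
in the motivic homotopy category. As $T$ is smooth and affine, it is represented by a morphism of varieties $g$ \cite[\S4.2]{AHW18}. Let $t$ be the coordinate on $\mathbb G_m$. The $\W(\Q)$-module $\W^*(T)$ is free on the squarefree monomials in $e_1,\dots,e_{2i}$ and $\langle t\rangle-1$, and the reduced Witt theory of the smash product is the summand spanned by the top monomial. Thus $g^*$ is injective, and
\[
g^*\kappa=a+e_1\cdots e_{2i}\,y_0
\]
with diagonal forms $a\in\W(\Q)$ and $y_0\in\W(\mathbb G_m)$.

The group $\W(\Q)$ has no odd torsion, so Lemma~\ref{lm:eigen} may be applied $i$ times. With Lemma~\ref{lm:theta} it gives
\[
g^*\psi_k(\kappa)=a+k^{2i}e_1\cdots e_{2i}\,y_0.
\]
Hence $\psi_k(\kappa)-k^{2i}\kappa$ is constant, and its boundary vanishes.

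Now a regular system of parameters of $R$ defines a morphism $\Spec R\to\A^c_S$ under which the preimage of the zero section is the closed point. By naturality the formula holds for the pullback $\kappa_R\in\W(U)$ of $\kappa$. It then holds for the classes $\langle a\rangle\kappa_R$ with $a\in R^\times$. For classes that extend to $R$ both sides are zero. By Theorem~\ref{thm:devissage}(1) and localization, these two kinds of classes generate $\W(U)$.
\end{proof}

\begin{theorem}\label{thm:upper}
Let $X$ be an integral regular scheme. For $i\ge1$ the group $\W^{(4i+1)}(X)/\W^{(4i+5)}(X)$ is annihilated by $2^{3+v_2(i)}$. Consequently
\[
N_j\Wnr(X)\subset\W^{(4j+5)}(X),
\]
and $N_j$ annihilates the purity defect of $X$ if $\dim X\le4j+4$.
\end{theorem}
\begin{proof}
Let $q$ be the generic class of $w\in\W(X-Z)$, where $\codim Z\ge4i+1$. By Lemma~\ref{lm:residue}, all the residues of $k^{2i}w-\psi_k(w)$ in codimension $4i+1$ vanish. Forms over a field are diagonalizable, so the generic class of this element is $(k^{2i}-1)q$. Lemma~\ref{lm:extension} and Corollary~\ref{cor:gaps} show that
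\[
(k^{2i}-1)q\in\W^{(4i+5)}(X)\quad\text{for all odd }k\ge1.
\]
Taking $k=3$, we see that the order of $q$ in the quotient divides $9^i-1$. Taking $k=p$, we see that this order is prime to every odd prime $p$. Since $v_2(9^i-1)=3+v_2(i)$, the first claim follows. The other claims follow from it, because $\Wnr(X)=\W^{(5)}(X)$.
\end{proof}

\section{Preliminaries on real and complex points}

In this section we set up the topological invariants used for the lower bounds. Let $G$ be the group of order two, acting on the complex points of a variety by conjugation. Cohomology has rational coefficients.

\begin{definition}
Let $E$ be a symmetric bundle over a smooth variety $U$. Over $U(\R)$ it splits as $E_+\oplus E_-$ into a positive and a negative definite part. Put
\[
\ph(E)=\sum_l\ph_l(E)=\ch\bigl((E_+-E_-)\otimes\CC\bigr),\qquad\ph_l(E)\in H^{4l}(U(\R)).
\]
This \emph{Pontryagin character} depends only on the Witt class of $E$, and $\ph_0$ is the signature.

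For a compact $G$-space $T$, the \emph{trace} $\tr\colon\K_G(T)\to\K(T^G)$ is the ring homomorphism that sends a complex $G$-bundle to the difference of its $(+1)$- and $(-1)$-eigenbundles over $T^G$.
\end{definition}

\begin{lemma}[cf.\ \cite{KSW16}]\label{lm:equivariant}
For $E$ as above there is a complex $G$-bundle on $U(\CC)$ whose eigenbundles over $U(\R)$ are $E_+\otimes\CC$ and $E_-\otimes\CC$.
\end{lemma}
\begin{proof}
Let $\varphi$ be the bilinear form on $E(\CC)$ and $\tau$ the conjugation. Choose a hermitian metric $h$ with $h(\tau x,\tau y)=\overline{h(x,y)}$, and define an antilinear operator $J$ by $\varphi(x,y)=h(x,Jy)$. Then $J$ commutes with $\tau$, and $J^2$ is positive. The fixed bundle $E_0$ of the antilinear involution $J(J^2)^{-1/2}$ is a $\tau$-stable real form of $E(\CC)$ on which $\varphi$ is positive definite. Over $U(\R)$ its $\tau$-eigenbundles are therefore $E_+$ and $\sqrt{-1}\,E_-$ for a splitting as above. Take $E_0\otimes_\R\CC$.
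\end{proof}

\begin{lemma}\label{lm:position}
Let $Z$ be a closed subset of codimension at least $c$ in a smooth variety $X$, and put $U=X-Z$.
\begin{enumerate}
\item The restriction $H^n(X(\R))\to H^n(U(\R))$ is bijective for $n\le c-2$.
\item Let $T$ be a finite $G$-CW complex with $\dim T^G<c$ and $\dim T<2c$. Every $G$-map $T\to X(\CC)$ is $G$-homotopic to a map into $U(\CC)$.
\end{enumerate}
\end{lemma}
\begin{proof}
By general position, the pair $(X(\R),U(\R))$ is $(c-1)$-connected and the pair $(X(\CC),U(\CC))$ is $(2c-1)$-connected. This gives (1). For (2), use the first pair to deform the map on the fixed cells. Then use the second pair to deform it on the free cells, one orbit at a time.
\end{proof}

\begin{definition}\label{def:test}
Fix $j\ge1$ and put $m=2j+2$. Let $D$ be the involution $(1,-1)$ of $\CC^m\oplus\CC^m$, and let $S^1\subset\CC$ be the unit circle. Put
\[
T_j=S^1\times\CP^{2m-1},\qquad\text{with $G$ acting by }(\omega,x)\mapsto(\bar\omega,Dx).
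\]
The fixed set is $\{\pm1\}\times(P_+\sqcup P_-)$, where $P_\pm\cong\CP^{m-1}$ are the projectivized eigenspaces of $D$. Thus $\dim T_j=8j+7$ and $\dim T_j^G=4j+2$.
\end{definition}

\begin{lemma}\label{lm:divisibility}
Let $\zeta\in\K_G(T_j)$ and $N\in\Z$. Suppose that $\tr\zeta$ equals $0$ on $\{1\}\times P_\pm$ and equals $\mp4N$ on $\{-1\}\times P_\pm$. Then $N_j$ divides $N$.
\end{lemma}
\begin{proof}
Let $L$ be the tautological line bundle. By the equivariant projective bundle theorem \cite[Proposition~3.9]{Seg68} we have $\zeta=\sum_{n<2m}\zeta_nL^n$ with $\zeta_n\in\K_G(S^1)$. The traces of $\zeta_n$ at $1$ and at $-1$ are both congruent to its rank modulo $2$. Write their difference as $2p_n$, and put $p(z)=\sum p_nz^n\in\Z[z]$.

The trace of $L$ on $P_\pm$ is $\pm L$. So the hypothesis gives $2p(\pm L)=\pm4N$ in $\K(P_\pm)=\Z[L]/(L-1)^m$, that is,
\[
p\equiv2N\bmod(z-1)^m,\qquad p\equiv-2N\bmod(z+1)^m.
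\]
Since $\deg p<2m$, it follows that $p'=p_1(1-z^2)^{m-1}$. Therefore
\[
4N=p(1)-p(-1)=p_1\int_{-1}^1(1-z^2)^{m-1}dz=\frac{2^{2m-1}p_1}{(2m-1)\binom{2m-2}{m-1}}.
\]
The $2$-adic valuation of the binomial coefficient is $\alpha(m-1)=\alpha(j)+1$. Hence $v_2(N)\ge(4j+3)-(\alpha(j)+1)-2=4j-\alpha(j)$.
\end{proof}

\section{Unramified classes of large order}

In this section we construct the varieties of Theorems~\ref{thm:B} and~\ref{thm:C}. Fix $j\ge1$, and put $m=2j+2$ and $n=4m$. Let $\Sym_a$ be the affine space of symmetric $a\times a$ matrices, and let $\Phi_a\subset\Sym_a$ be the open subset of invertible ones.

\begin{lemma}\label{lm:base}
Put $Y_i=(\HP^1)^{2i}$ and $Y=Y_1\times\dots\times Y_j$, and embed $Y_i$ in $Y$ by means of the base points. For some $r>0$ there is a morphism $s\colon Y\to\Phi_r$ with the following properties.
\begin{enumerate}
\item The form $s$ is hyperbolic over the function field of $Y$.
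\item The space $Y_i(\R)$ is homotopy equivalent to $(S^2)^{2i}$, and the restriction of $\ph(s)$ to it is a nonzero class $\sigma_i$ of the top degree $4i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $E$ be the orthogonal sum of the pullbacks of the symmetric bundles $\Hs^{\boxtimes2i}$ on the $Y_i$. It is generically hyperbolic, because $\Hs$ is. As $Y$ is affine, $E\oplus E'$ is trivial for some vector bundle $E'$. Since $E\cong E^\vee$, the orthogonal sum of two copies of $E$ and the hyperbolic form on $E'\oplus E'^\vee$ has trivial underlying bundle. Let $s$ be its Gram matrix. Then (1) holds, and $\ph(s)=2\ph(E)$.

We have $\HP^1(\R)\simeq U(2)/U(1)^2=\CP^1$, and a compatible complex structure $I$ turns $\Hs$ into a line bundle $L$ of degree $\pm1$. The definite parts of $\Hs^{\boxtimes2i}$ are the eigenbundles of the involution $I^{\boxtimes2i}$. Their complexified difference is $\pm(L-\bar L)^{\boxtimes2i}$, whose Chern character is $\pm2^{2i}$ times the top class. The other summands of $E$ are hyperbolic on $Y_i$.
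\end{proof}

\begin{definition}\label{def:X}
For $(y,A)\in Y\times\Sym_{r+n}$, regard
\[
\det\bigl(A-v\,(s(y)\oplus0_n)\bigr)
\]
as a form of degree $r$ in the homogeneous coordinates of $v\in\PP^1$. Its value at $v=\infty$ is $\pm\det s(y)\det A''$, where $A''$ is the lower right $n\times n$ block of $A$. Let
\[
X\subset Y\times\PP^1\times\Sym_{r+n}
\]
be the locus where this form does not vanish. It is a smooth variety, and it is affine because $\mathcal O(r)$ is ample and $Y$ is affine. Let $q\in\W(\Q(X))$ be the class of the matrix $A-v(s\oplus0_n)$. Define
\[
\iota\colon Y\times\Phi_{r+n}\to X,\qquad(y,M)\mapsto(y,0,M).
\]
\end{definition}

\begin{lemma}\label{lm:unramified}
The class $q$ is unramified.
\end{lemma}
\begin{proof}
The matrix is invertible away from the divisor $v=\infty$. At the generic point of this divisor, $v^{-1}$ is a uniformizer and $A''$ is invertible. There the form is isometric to $A''\perp\langle v\rangle(-s+v^{-1}C)$, where $C$ is the Schur complement of $A''$ in $A$. Its second residue is the class of $-s$, which is zero by Lemma~\ref{lm:base}(1).
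\end{proof}

\begin{lemma}\label{lm:vanishing}
Let $y_0$ be the base point of $Y$ and let $1\le l\le j$. For every $\gamma\in H^{4l}(X(\R))$, the class $\iota^*\gamma$ vanishes on the components of $\{y_0\}\times\Phi_{r+n}(\R)$ of signature $0$ and $\pm4$.
\end{lemma}
\begin{proof}
Consider the two maps
\[
g_\pm\colon Y(\R)\times\Phi_n(\R)\to Y(\R)\times\Phi_{r+n}(\R),\qquad(y,M)\mapsto(y,\pm s(y)\oplus M).
\]
The following three paths in $X(\R)$ join $\iota g_-(y,M)$ to $\iota g_+(y,M)$:
\begin{align*}
&\bigl(y,\,v,\,(v-1)s(y)\oplus M\bigr),&&v\text{ running from $0$ to $1$},\\
&\bigl(y,\,v,\,0_r\oplus M\bigr),&&v\text{ running from $1$ through $\infty$ to $-1$},\\
&\bigl(y,\,v,\,(v+1)s(y)\oplus M\bigr),&&v\text{ running from $-1$ to $0$}.
\end{align*}
They depend continuously on $(y,M)$, so $g_+^*\iota^*\gamma=g_-^*\iota^*\gamma$.

The maps $g_\pm$ preserve the signature, because $s$ has signature zero. Fix one of the signatures $0,\pm4$. The corresponding components of $\Phi_n(\R)$ and $\Phi_{r+n}(\R)$ are homotopy equivalent to Grassmannians $O(a+a')/(O(a)\times O(a'))$ with $a,a'\ge4j+2$. In degrees at most $4j$ their cohomology is that of $BO$. It is thus the polynomial ring on the classes $x_i=\ph_i$, $i\ge1$, of the tautological form. By the K\"unneth formula,
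\[
\iota^*\gamma=F(x_1,\dots,x_l)+\sum_\nu\gamma_\nu F_\nu(x_1,\dots,x_l),
\]
where the classes $\gamma_\nu\in H^*(Y(\R))$ have positive degree. We have to show that $F=0$.

Restrict $g_\pm$ to $Y_i(\R)\times\Phi_n(\R)$. Then $g_\pm^*$ sends $x_i$ to $x_i\pm\sigma_i$ and fixes the other generators. The product of $\sigma_i$ with any class of positive degree on $Y_i(\R)$ is zero. Hence
\[
0=g_+^*\iota^*\gamma-g_-^*\iota^*\gamma=2\sigma_i\,\frac{\partial F}{\partial x_i}.
\]
So all the partial derivatives of $F$ vanish. Since $F$ is homogeneous of positive degree, $F=0$.
\end{proof}

\begin{theorem}\label{thm:lower}
The order of $q$ in $\Wnr(X)/\W^{(4j+5)}(X)$ is $N_j$.
\end{theorem}
\begin{proof}
The order divides $N_j$ by Theorem~\ref{thm:upper}. Conversely, suppose that $Nq$ is the generic class of a symmetric bundle $E$ on $U=X-Z$, where $\codim Z\ge4j+5$. By Lemma~\ref{lm:position}(1), the classes $\ph_l(E)$ with $0\le l\le j$ extend to classes $\gamma_l$ on $X(\R)$. The real points of a dense open subvariety are dense in $X(\R)$, so the value of the locally constant function $\gamma_0$ at $\iota(y,M)$ is $N$ times the signature of $M$.

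We now map the space $T_j$ of Definition~\ref{def:test} to $X(\CC)$. Identify $\CC^m\oplus\CC^m$ with $\R^n$, so that $D$ becomes the real matrix $1_{2m}\oplus(-1_{2m})$. For $x\in\CP^{2m-1}$, let $\pi_x$ be the real symmetric matrix of the orthogonal projection onto the real plane $x$. Put $\Gamma=1_{2m}\oplus\sqrt{-1}\cdot1_{2m}$ and
\[
f(\omega,x)=\Gamma\bigl(1+(\omega-1)\pi_x\bigr)\Gamma\in\Phi_n(\CC).
\]
We have $\bar\Gamma=\Gamma D=D\Gamma$ and $\pi_{Dx}=D\pi_xD$, so $f$ is a $G$-map. On the fixed set,
\[
f(1,x)=D,\qquad f(-1,x)=D\mp2\pi_x\quad\text{for }x\in P_\pm,
\]
and these matrices have signatures $0$ and $\mp4$.

By Lemma~\ref{lm:position}(2), the $G$-map $\iota(y_0,s(y_0)\oplus f)\colon T_j\to X(\CC)$ can be deformed into $U(\CC)$. Let $\zeta\in\K_G(T_j)$ be the pullback of the $G$-bundle that Lemma~\ref{lm:equivariant} attaches to $E$. Since $\dim T_j^G=4j+2$, the class $\ch(\tr\zeta)$ is the pullback of $\gamma_0+\dots+\gamma_j$. The deformation keeps $T_j^G$ inside $X(\R)$, so this pullback may be computed with the original map. By Lemma~\ref{lm:vanishing} only $\gamma_0$ contributes.

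The Chern character is injective on $\K(P_\pm)$. Hence $\tr\zeta$ equals $0$ on $\{1\}\times P_\pm$ and $\mp4N$ on $\{-1\}\times P_\pm$. Lemma~\ref{lm:divisibility} shows that $N_j$ divides $N$.
\end{proof}

For projective varieties we use a simpler test, the classical divisibility of traces at isolated fixed points of an involution.

\begin{theorem}\label{thm:projective}
Let $d\ge12$ and $a=\lceil\log_2d\rceil$. Let $V\to\PP^1$ be the projective quadric bundle given by
\[
x_1^2+\dots+x_d^2=h(t)x_0^2,\qquad h(t)=(t^2-1)(4-t^2),
\]
where $h$ is regarded as a binary quartic. Then $V$ is smooth of dimension $d$, and the class $q'=2^a\langle(t-1)(t-2)\rangle$ is unramified on $V$. Its order in the purity defect is divisible by $2^{\lfloor d/2\rfloor-a-1}$.
\end{theorem}
\begin{proof}
The variety is smooth because $h$ has simple roots. The function $(t-1)(t-2)$ has odd order only along the fibres over $1$ and $2$. Over their function fields the form $d\langle1\rangle$ is isotropic, so the Pfister form $2^a\langle1\rangle$ is hyperbolic. Thus $q'$ is unramified.

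The space $V(\R)$ has two components, lying over $[-2,-1]$ and $[1,2]$, and the signatures of $q'$ on them are $2^a$ and $-2^a$. Consider the points of $V(\CC)$ with $t\in[-1,1]$, $x_0=1$ and $x_1,\dots,x_d$ purely imaginary. They form a $G$-sphere, the one-point compactification of $\R^d$ with the action $x\mapsto-x$. Its two fixed points $t=\pm1$ lie on different components of $V(\R)$. It contains the compactification $\Sigma$ of $\CC^{\lfloor d/2\rfloor}$ with the same action.

Suppose that $Nq'$ comes from $\W(V)$. Then Lemma~\ref{lm:equivariant} gives a class in $\K_G(\Sigma)$ whose traces at the two fixed points differ by $2^{a+1}N$. By the Thom isomorphism \cite[Proposition~3.2]{Seg68}, the classes vanishing at infinity are the multiples of the Bott class. The trace of the Bott class at the origin is $2^{\lfloor d/2\rfloor}$, so this number divides $2^{a+1}N$.
\end{proof}

\section{Regular rings of prescribed dimension}

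In this section we complete the proof of Theorem~\ref{thm:A}. As in \cite{CF68}, we lower the dimension of a ring by adjoining variables that destroy the ideals of large height. Here each step is a Jouanolou device, so that Lemma~\ref{lm:homotopy} applies.

\begin{lemma}\label{lm:claborn}
Let $X=\Spec A_0$ be a smooth affine variety and let $1\le d\le\dim X$. There is a regular noetherian domain $B$ of dimension $d$, flat over $A_0$, with the following property: if the image of a class $q\in\Wnr(X)$ in the Witt group of the fraction field of $B$ comes from $\W(B)$, then $q\in\W^{(d+1)}(X)$.
\end{lemma}
\begin{proof}
We give the unit ideal infinite height. Suppose that a smooth domain $A_n$ and an ideal $I_n=(a_1,\dots,a_r)\subset A_n$ of height greater than $d$ have been chosen. Put
\[
A_{n+1}=A_n[t_1,\dots,t_r]/(a_1t_1+\dots+a_rt_r-1),\qquad X_n=\Spec A_n.
\]
Then $X_{n+1}$ is a torsor under a vector bundle over $X_n-V(I_n)$, so $A_{n+1}$ is again a smooth domain. A prime of $A_n$ that does not contain $I_n$ generates a prime of the same height in $A_{n+1}$. This applies to every prime of height at most $d$. By flatness, an ideal of height greater than $d$ generates an ideal of height greater than $d$.

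Each $A_n$ is countable and noetherian, so it has countably many ideals. By a diagonal enumeration we can choose the $I_n$ so that every ideal $I\subset A_n$ of height greater than $d$ satisfies $IA_{n'}=I_{n'}$ for some $n'\ge n$. Put $B=\bigcup A_n$. Then every such $I$ generates the unit ideal of $B$.

Let $\mathfrak P$ be a prime of $B$, and put $\mathfrak p_n=\mathfrak P\cap A_n$. The height of $\mathfrak p_n$ is at most $d$, and $\mathfrak p_{n+1}$ contains the prime $\mathfrak p_nA_{n+1}$, which has the same height as $\mathfrak p_n$. So the heights stabilize, and $\mathfrak P=\mathfrak p_nB$ for large $n$. By Cohen's theorem $B$ is noetherian. For large $n$ the map $(A_n)_{\mathfrak p_n}\to B_{\mathfrak P}$ is flat and local, and its closed fibre is a field. Hence $B_{\mathfrak P}$ is regular, of dimension equal to the height of $\mathfrak p_n$. A prime of $A_0$ of height $d$ generates a prime of $B$, so $\dim B=d$.

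Suppose that $q$ comes from $\W(B)$. Then it comes from $\W(A_n)$ for some $n$, and in particular it lies in $\W^{(d+1)}(X_n)$. Lemma~\ref{lm:homotopy} shows that it lies in
\[
\W^{(d+1)}(X_{n-1}-V(I_{n-1}))=\W^{(d+1)}(X_{n-1}).
\]
Repeating this step gives $q\in\W^{(d+1)}(X)$.
\end{proof}

\begin{theorem}\label{thm:rings}
Let $d\ge1$ and $j=\lfloor(d-1)/4\rfloor$. There is a regular noetherian domain of dimension $d$ containing $\Q$ whose purity defect has an element of order $N_j$.
\end{theorem}
\begin{proof}
The case $j=0$ is trivial. For $j\ge1$ take $X$ and $q$ from Definition~\ref{def:X}, and let $B$ be the ring given by Lemma~\ref{lm:claborn}. By flatness, a prime of $B$ of height one lies over a point of $X$ of codimension at most one. So $q$ is unramified on $\Spec B$.

Suppose that $Nq$ comes from $\W(B)$. Then $Nq\in\W^{(d+1)}(X)$, and this group is $\W^{(4j+5)}(X)$ by Corollary~\ref{cor:gaps}. Theorem~\ref{thm:lower} shows that $N_j$ divides $N$. On the other hand, $N_jq$ comes from $\W(B)$ by Theorem~\ref{thm:upper}.
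\end{proof}

\end{document}
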